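\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}

\title{Faster Algorithms for $4$-Clique and $k$-Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-Clique problem asks whether an $n$-vertex graph has $k$ pairwise adjacent vertices. For four decades, the fastest algorithms have divided the $k$ vertices into three groups and computed one matrix product. With the present bounds on matrix multiplication, this takes time $n^{3.125+o(1)}$ for $k=4$, time $n^{4+o(1)}$ for $k=5$, and time $n^{0.75k+O(1)}$ in general. The Clique Conjectures assert that this method is optimal. The case $k=4$ is the assumption behind the super-cubic lower bound for All-Pairs Min-Cut of Abboud et al.\ [ICALP 2019].

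We give deterministic algorithms that are faster by polynomial factors:
\begin{itemize}
\item $4$-cliques can be counted in time $O(n^{3.1204})$.
\item $5$-cliques can be counted in time $O(n^{3.936})$. The classical method needs time $\Omega(n^4)$ no matter how fast matrices can be multiplied.
\item $k$-cliques can be counted in time $O(n^{0.7487k+5})$. The same algorithm solves Max-Cut and Max-$2$-SAT in time $O(2^{0.7487n})$, improving on the time $2^{0.75n+o(n)}$ of Williams's algorithm.
\end{itemize}
We obtain a polynomial improvement for every $k\ge4$ other than $6,9,\dots,24$. Our algorithms write the number of cliques as a sum of two terms, and evaluate the two terms with different groupings of the vertices. For each term, a polynomially small part of the usual matrix product suffices.
\end{abstract}

\section{Introduction}

Clique detection is one of the main sources of conditional lower bounds for problems in polynomial time. Let $\omega(p,q,r)$ be the exponent of multiplying an $n^p\times n^q$ matrix by an $n^q\times n^r$ matrix, and let $\omega=\omega(1,1,1)$. Ne\v{s}et\v{r}il and Poljak~\cite{NP85} solved $k$-Clique by treating three groups of $k/3$ vertices as the corners of a triangle. Eisenbrand and Grandoni~\cite{EG04} used rectangular products when $3$ does not divide $k$. The resulting exponent is
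\begin{equation}\label{eq:classical}
\omega\big(\lfloor k/3\rfloor,\ \lfloor (k+1)/3\rfloor,\ \lfloor (k+2)/3\rfloor\big).
\end{equation}
To our knowledge, every later improvement of the exponent for general graphs has come from a better bound on~\eqref{eq:classical}. The present bounds~\cite{OAI26a,Uzn26} are $\omega\le9/4$, $\omega(1,1,2)\le25/8$ and $\omega(1,2,2)=4$.

The $k$-Clique Conjecture~\cite{ABV15} asserts that~\eqref{eq:classical} cannot be improved for large $k$. The $4$-Clique Conjecture, used for instance in~\cite{BGL17}, makes the same assertion for $k=4$. Abboud, Georgiadis, Italiano, Krauthgamer, Parotsidis, Trabelsi, Uzna\'nski and Wolleb-Graf~\cite{AGI19} brought it to the study of connectivity. They asked whether All-Pairs Min-Cut in digraphs admits a cubic algorithm, and gave evidence against one by a reduction from $4$-Clique. Huang et al.~\cite{HLSW23} extended the reduction to vertex connectivity in undirected graphs. These lower bounds are now usually stated as $n^{\omega(1,1,2)-o(1)}$; see~\cite{AJ23}. Is the assumption behind them true?

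\subparagraph{Related Work.}
The closest work is Fischer's refutation of the Hyperclique Hypothesis~\cite{Fis26}; see also Alman et al.~\cite{ALPPW26}. Fischer uses a \emph{swap identity} to rewrite the hyperclique polynomial as a signed sum, and evaluates each summand in the cheaper of two orders. As he explains, the recent refutations of the Exponential Time Hypothesis by Anthropic and by OpenAI use related ideas, the two-dimensional swap identity appears in the former, and mixed evaluation orders are captured by the two-slice rank of Brand, Kaski and Wang. We take the identity and the idea of mixing two orders from this line of work.

The hyperclique algorithms compete against exhaustive search, so they can afford to break an instance into many independent pieces. For cliques in graphs, the bound to beat already uses fast matrix multiplication, and breaking a product into pieces loses a polynomial factor. The main task in this paper is to gain more than is lost in this way.

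Austrin, Kaski and Kubjas~\cite{AKK22} proved that counting $k$-cliques takes time $\Omega(n^{\lceil2k/3\rceil})$ in the tensor-network model, which contains the algorithms of~\cite{NP85,EG04}. Williams~\cite{Wil05} applied the three-group method to Max-Cut and Max-$2$-SAT, and obtained time $2^{\omega n/3+o(n)}$.

\subsection{Our Contribution}

\subparagraph{New Algorithms.}
Our first result concerns the two smallest cliques beyond the triangle.

\begin{theorem}\label{thm:small}
There are deterministic algorithms that count the $4$-cliques of an $n$-vertex graph in time $O(n^{3.1204})$, and its $5$-cliques in time $O(n^{3.936})$.
\end{theorem}

For large cliques, the saving in the exponent grows linearly with $k$.

\begin{theorem}\label{thm:large}
For every fixed $k$, the $k$-cliques of an $n$-vertex graph can be counted deterministically in time $O(n^{0.7487k+5})$. Moreover, Max-Cut on $n$ vertices and Max-$2$-SAT on $n$ variables can be solved deterministically in time $O(2^{0.7487n})$.
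\end{theorem}

Together, the two methods cover almost all clique sizes.

\begin{theorem}\label{thm:all}
Let $k\ge4$ with $k\notin\{6,9,12,15,18,21,24\}$, and let $\beta_k$ be the upper bound on~\eqref{eq:classical} given by Theorem~\ref{thm:mm} below. There is $\eps_k>0$ such that $k$-cliques can be counted deterministically in time $O(n^{\beta_k-\eps_k})$.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{llll}
\hline\hline
Problem & Previous time & New time & Reference\\
\hline
$4$-Clique & $n^{3.125+o(1)}$ \cite{EG04,Uzn26} & $O(n^{3.1204})$ & Theorem~\ref{thm:small}\\
$5$-Clique & $n^{4+o(1)}$ \cite{EG04,Uzn26} & $O(n^{3.936})$ & Theorem~\ref{thm:small}\\
$k$-Clique & $n^{0.75k+O(1)}$ \cite{NP85,OAI26a} & $O(n^{0.7487k+5})$ & Theorem~\ref{thm:large}\\
Max-Cut, Max-$2$-SAT & $2^{0.75n+o(n)}$ \cite{Wil05,OAI26a} & $O(2^{0.7487n})$ & Theorem~\ref{thm:large}\\
\hline
\end{tabular}
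\caption{Previous and new running times. Both columns use the same bounds on matrix multiplication.}
\end{table}

\subparagraph{Consequences for Lower Bounds.}
The running times above are unconditional. Hence the conjectures are false when read as statements that the current running times are optimal. They can also be read as statements about the true value of~\eqref{eq:classical}. In that reading:
\begin{itemize}
\item The conjecture for $k=5$ is false, because $\omega(1,2,2)\ge4$ trivially. Our algorithm also goes below the tensor-network bound of~\cite{AKK22}.
\item The $4$-Clique Conjecture is false unless $\omega(1,1,2)\le3.1204$.
\item The $k$-Clique Conjecture is false unless $\omega\le2.2461$.
\end{itemize}
Lower bounds matching the present upper bounds have been announced for both square and rectangular matrix multiplication~\cite{OAI26b,Rect26}. They would exclude both exceptions. Our proofs do not use them.

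In particular, the reduction of~\cite{AGI19} cannot establish a lower bound of $n^{3.125-o(1)}$ for All-Pairs Min-Cut. We do not obtain a faster algorithm for that problem, and our exponent for $4$-Clique is still above $3$. The lower bounds for combinatorial algorithms are not affected.

\section{Preliminaries}

Logarithms are binary, $h$ is the binary entropy function, $\dist$ is Hamming distance, and $\delta_{ii'}$ is $1$ if $i=i'$ and $0$ otherwise. A task \emph{has exponent} $t$ if it can be done in time $n^{t+o(1)}$.

\subparagraph{Clique sums.}
A \emph{clique sum} on indices $v_1,\dots,v_k$ is
\[
\sum_{v_1,\dots,v_k}\ \prod_{p<q}w_{pq}(v_p,v_q),
\]
where the $w_{pq}$ are integer matrices. We drop the subscript of $w$ when it is clear from the arguments. If every $w_{pq}$ is the adjacency matrix of a graph, the sum is $k!$ times the number of $k$-cliques. We may merge a group of indices into one index that ranges over tuples; factors inside the group are absorbed into one of the matrices incident to it. We may also enlarge the range of an index by padding with zeros.

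\subparagraph{Matrix multiplication.}
The function $\omega(p,q,r)$ is symmetric and monotone. For $p,q,r>0$ let
\begin{equation}\label{eq:Phi}
\Phi(p,q,r)=\frac{p+q+r}{2}+\frac14\Big(\frac{pq}{r}+\frac{pr}{q}+\frac{qr}{p}\Big)
=p+q+\frac{pqr}{4}\Big(\frac1r-\frac1p-\frac1q\Big)^2 .
\end{equation}
We use the following extension of the bound $\omega\le9/4$ as a black box.

\begin{theorem}[{\cite[Theorem 1.1]{Uzn26}; see also \cite{ABZ26}}]\label{thm:mm}
Let $p\ge q\ge r>0$. Over fields of characteristic zero, $\omega(p,q,r)=p+q$ if $r\le pq/(p+q)$, and $\omega(p,q,r)\le\Phi(p,q,r)$ otherwise.
\end{theorem}

By the second expression in~\eqref{eq:Phi}, we have $\omega(p,q,r)\le\Phi(p,q,r)$ for all $p,q,r>0$.

\subparagraph{Arithmetic.}
A Kronecker product of $L$ square matrices of constant order $t$ can be applied to a vector with $O(Lt^L)$ operations, one factor at a time. This is Yates's algorithm.

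We compute exactly in $\mathbb Q(\sqrt{-1})$. Our algorithms have constantly many stages, each made of sums of products, Yates transforms, or recursive applications of a fixed bilinear matrix multiplication algorithm. The recursions have depth $O(\log n)$. After clearing denominators, weights of $B$ bits therefore give intermediate values of $O(B+\log n)$ bits. We count only arithmetic operations from now on.

\subparagraph{Triangle labels.}
We need the classical construction of Ruzsa and Szemer\'edi~\cite{RS78}.

\begin{lemma}\label{lem:rs}
For every $L$ there are a multiple $m=2^{L+o(L)}$ of $2^L$ and triples $(x_f,y_f,z_f)\in[m]^3$, for $f\in[4^L]$, such that
\[
x_f=x_{f'},\quad y_f=y_{f''},\quad z_{f'}=z_{f''}\qquad\Longrightarrow\qquad f=f'=f''.
\]
They can be constructed in time $4^{L+o(L)}$.
\end{lemma}
\begin{proof}
Behrend~\cite{Beh46} constructs a set $B\subseteq[m_0]$ of size $m_0^{1-o(1)}$ with no nontrivial three-term arithmetic progression, and the construction takes time $m_0^{1+o(1)}$. Choose $m_0=2^{L+o(L)}$ with $m_0|B|\ge4^L$. Take any $4^L$ of the triples $(t,t+g,t+2g)$ with $t\in[m_0]$ and $g\in B$, and let $m$ be $3m_0$ rounded up to a multiple of $2^L$. If three triples with differences $g,g',g''$ satisfy the equalities, then $g+g''=2g'$. Thus $g=g'=g''$, and the triples coincide.
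\end{proof}

\section{Overview of Our Algorithmic Approach}

\subsection{Small Cliques}

Write the $4$-clique sum as
\[
\sum_{a,b,c,d}P(a,b,c)\,X(a,d)\,Y(b,d)\,Z(c,d),
\]
where $P$ indicates triangles. We can evaluate it by pairing $X$ with $Y$ and $P$ with $Z$, or by pairing $X$ with $Z$ and $P$ with $Y$. Either way, the expensive step multiplies an $n^2\times n$ matrix by an $n\times n$ matrix.

\subparagraph{Creating a crossing.}
Lemma~\ref{lem:rs} replaces $d$ by three indices $x,y,z$ of size about $\sqrt n$, each shared by only two of $X,Y,Z$. Now $a$ joins $X$ to $P$, and $z$ joins $Y$ to $Z$. In both pairings, these two indices connect one pair to the other. We call this a \emph{crossing}.

\subparagraph{Splitting the crossing.}
We apply the swap identity to $L\approx\frac12\log n$ bits of $a$ and of $z$. Each bit gives two terms, one of rank one for the first pairing and one of rank one for the second. We send each of the $2^L$ resulting terms to the pairing favored by most of its bits. The terms are never evaluated one at a time. All terms sent to one pairing depend on only about $(2\sqrt3)^L$ linear functionals of each $2^L\times2^L$ block of the matrix product.

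\subparagraph{Computing part of a product.}
Having fewer outputs does not by itself make a matrix product cheaper. However, after one of three changes of basis, each of our functionals reads only entries $(i,j)$ with $\dist(i,j)\le L/3$. We cover these entries by products of two Hamming balls, and multiply the corresponding submatrices. This replaces the $n^2\times n$ output by about $n^{0.1836}$ outputs of size $n^{1.8250}\times n^{0.9591}$. Each of them is cheaper than the original by a factor of about $n^{0.1882}$, which gives the gain. Covers of this kind are familiar from near-neighbor search~\cite{Dub10,MO15}.

\subsection{Large Cliques}

For large $k$ we use three large groups $b,c,e$ and two small groups $a,d$. The small groups join $b$ in one evaluation and $c$ in the other. The crossing then lies within one dimension of the matrix product, and splitting it simply shortens that dimension. The three dimensions can no longer be equal, which has a cost. If the small groups hold an $\eps$ fraction of the vertices, this cost is $O(\eps^2k)$ in the exponent, because $\Phi$ is smooth and symmetric. The gain is proportional to $\eps k$.

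\section{Structure of Crossings}\label{sec:crossing}

We call the following four matrices \emph{letters}. Up to scalars, they are the Pauli matrices.
\[
I=\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
R=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
S=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Up to sign, the letters form a group under multiplication. Any two distinct letters other than $I$ anticommute.

A \emph{word} is a Kronecker product $W=W_1\otimes\dots\otimes W_L$ of letters, with rows and columns indexed by $\{0,1\}^L$. For a letter $Q$, let $\cW_Q$ be the set of words in which $Q$ occurs at least $L/2$ times. Then
\begin{equation}\label{eq:count}
|\cW_Q|=\sum_{r\ge L/2}\binom Lr3^{L-r}\le2^L3^{L/2}=2^{(2-\theta)L},
\qquad\text{where }\theta=1-\tfrac12\log3>0.2075 .
\end{equation}

The next lemma combines the swap identity (see~\cite{Fis26}) with a majority argument in the style of Croot, Lev and Pach~\cite{CLP17}. We make no priority claim for it.

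\begin{lemma}\label{lem:crossing}
There are coefficients $\gamma_W,\gamma'_W\in2^{-L}\mathbb Z$, each of $O(L)$ bits and computable in time $L^{O(1)}$, such that for all $i,j,i',j'\in\{0,1\}^L$,
\[
\delta_{ii'}\delta_{jj'}=\sum_{W\in\cW_J}\gamma_W\,W[i,j]\,W[i',j']\;+\sum_{W\in\cW_I}\gamma'_W\,W[i,j']\,W[i',j].
\]
\end{lemma}
\begin{proof}
First let $i,j,i',j'$ be single bits. Put $F=J[i,j]J[i',j']$ and $G=I[i,j']I[i',j]$. The swap identity states that
\begin{equation}\label{eq:swap}
\delta_{ii'}\delta_{jj'}=F+G .
\end{equation}
Indeed, if $i=j$ then $F=0$ and $G=\delta_{ii'}\delta_{jj'}$. If $i\ne j$, then $(F,G)$ equals $(1,0)$ for $(i',j')=(i,j)$, equals $(-1,1)$ for $(i',j')=(j,i)$, and equals $(0,0)$ otherwise.

The letters form an orthogonal basis of the $2\times2$ matrices, and each has squared norm $2$. Summing over the four letters $Q$, we get
\[
\delta_{ii'}\delta_{jj'}=\tfrac12\sum_QQ[i,j]Q[i',j']=\tfrac12\sum_QQ[i,j']Q[i',j].
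\]
Subtracting $F$ from the first expression and $G$ from the second gives
\begin{equation}\label{eq:FG}
G=\sum_Q\pm\tfrac12\,Q[i,j]Q[i',j'],\qquad F=\sum_Q\pm\tfrac12\,Q[i,j']Q[i',j].
\end{equation}
The sign is negative only for $Q=J$ in the first sum, and only for $Q=I$ in the second.

Now multiply~\eqref{eq:swap} over the $L$ positions and expand the product into $2^L$ terms. In a term with at least $L/2$ factors $F$, rewrite every factor $G$ by~\eqref{eq:FG}. The result is a combination of products $W[i,j]W[i',j']$ with $W\in\cW_J$. Every other term has more than $L/2$ factors $G$. In such a term, rewrite every factor $F$ by~\eqref{eq:FG}, which gives a combination of products $W[i,j']W[i',j]$ with $W\in\cW_I$. If $W$ has $r$ letters $J$ and $r'$ letters $I$, the collected coefficients are
\[
\gamma_W=\sum_{s\ge L/2}\binom rs(-1)^{r-s}2^{s-L},\qquad
\gamma'_W=\sum_{s>L/2}\binom{r'}s(-1)^{r'-s}2^{s-L}.\qedhere
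\]
\end{proof}

We next apply Lemma~\ref{lem:crossing} to the part of a clique sum that involves two indices $a$ and $d$. Let $a\in[A]$ and $d\in[D]$, where $2^L$ divides $A$ and $4^L$ divides $D$. Consider arrays $P(a)$, $X(a,d)$, $Y(d)$ and $Z(d)$.

Write $d=(d_0,f)$ with $f\in[4^L]$. Using the labels of Lemma~\ref{lem:rs}, define for $x,y,z\in[m]$
\begin{gather*}
\hat X(a,d_0,x,y)=\sum_{f:\,(x_f,y_f)=(x,y)}X(a,(d_0,f)),\\
\hat Y(d_0,x,z)=\sum_{f:\,(x_f,z_f)=(x,z)}Y(d_0,f),\qquad
\hat Z(d_0,y,z)=\sum_{f:\,(y_f,z_f)=(y,z)}Z(d_0,f).
\end{gather*}
Split off the last $L$ bits of $a$ and of $z$, writing $a=a_0i$ and $z=z_0j$ with $i,j\in\{0,1\}^L$. Let $\tau$ range over the tuples $(a_0,d_0,t,z_0)$ with $t\in[m]$. There are $AD\cdot2^{-2L+o(L)}$ such tuples. For a word $W$, define
\begin{align*}
[XY]_{W,\tau}&=\sum_{i,j}W[i,j]\sum_x\hat X(a_0i,d_0,x,t)\,\hat Y(d_0,x,z_0j),\\
[PZ]_{W,\tau}&=\sum_{i,j}W[i,j]\,P(a_0i)\,\hat Z(d_0,t,z_0j),\\
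[XZ]_{W,\tau}&=\sum_{i,j}W[i,j]\sum_y\hat X(a_0i,d_0,t,y)\,\hat Z(d_0,y,z_0j),\\
[PY]_{W,\tau}&=\sum_{i,j}W[i,j]\,P(a_0i)\,\hat Y(d_0,t,z_0j).
\end{align*}

\begin{lemma}\label{lem:split}
With this notation,
\[
\sum_{a,d}P(a)X(a,d)Y(d)Z(d)
=\sum_{W\in\cW_J}\sum_\tau\gamma_W[XY]_{W,\tau}[PZ]_{W,\tau}
+\sum_{W\in\cW_I}\sum_\tau\gamma'_W[XZ]_{W,\tau}[PY]_{W,\tau}.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:rs}, for fixed $a$ and $d_0$,
\[
\sum_{x,y,z}\hat X(a,d_0,x,y)\,\hat Y(d_0,x,z)\,\hat Z(d_0,y,z)=\sum_fX(a,(d_0,f))\,Y(d_0,f)\,Z(d_0,f).
\]
Hence the left side of the lemma equals
\[
\sum_{a_0,d_0,x,y,z_0}\ \sum_{i,j,i',j'}\delta_{ii'}\delta_{jj'}\;
\hat X(a_0i,d_0,x,y)\,\hat Y(d_0,x,z_0j)\,P(a_0i')\,\hat Z(d_0,y,z_0j').
\]
Substitute Lemma~\ref{lem:crossing}. In a term $W[i,j]W[i',j']$, the indices $i,j,x$ occur only with $\hat X$ and $\hat Y$, and the indices $i',j'$ occur only with $P$ and $\hat Z$. Setting $t=y$ gives the first sum. In a term $W[i,j']W[i',j]$, the indices $i,j',y$ occur only with $\hat X$ and $\hat Z$, and $i',j$ occur only with $P$ and $\hat Y$. Setting $t=x$ gives the second sum.
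\end{proof}

\section{Deterministic Algorithms for Small Cliques}\label{sec:small}

\subsection{Covering the Close Pairs}

\begin{definition}\label{def:adm}
For rationals $\alpha,\beta\in(0,\frac12]$, let $\rho_1=(2\alpha+\beta)/3$ and $\rho_2=(2\alpha+1-\beta)/3$. The pair $(\alpha,\beta)$ is \emph{admissible} if $\rho_2\le\frac12$. For an admissible pair, let
\[
\eta=1-\tfrac23h(\alpha)-\tfrac13h(\beta),\qquad \mu=1-h(\rho_1),\qquad \nu=1-h(\rho_2).
\]
\end{definition}

Note that $\rho_1\le\frac12$, and that $\mu,\nu\le\eta$ by the concavity of $h$. Fix an admissible pair, and suppose that $L/3$, $2\alpha L/3$ and $\beta L/3$ are integers. Call a pair $i,j\in\{0,1\}^L$ \emph{close} if $\dist(i,j)\le L/3$. A string $v\in\{0,1\}^L$ \emph{covers} $(i,j)$ if $\dist(v,i)\le\rho_1L$ and $\dist(v,j)\le\rho_2L$.

\begin{lemma}\label{lem:cover}
There is a set of $2^{\eta L}L^{O(1)}$ strings that together cover all close pairs. It can be found in time $8^LL^{O(1)}$.
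\end{lemma}
\begin{proof}
Fix a close pair $(i,j)$, and a set $\Delta$ of exactly $L/3$ positions that contains all positions where $i$ and $j$ differ. Obtain $v$ from $i$ by flipping $2\alpha L/3$ random positions outside $\Delta$ and $\beta L/3$ random positions inside $\Delta$. Then $\dist(v,i)=\rho_1L$.

Outside $\Delta$, the strings $v$ and $j$ differ in $2\alpha L/3$ positions. In each position of $\Delta$ they differ with probability $\beta$ or $1-\beta$. So the expected number of differences in $\Delta$ is at most the integer $M=(1-\beta)L/3$. By Markov's inequality, there are at most $M$ differences in $\Delta$ with probability at least $1/(M+1)$, and in that case $\dist(v,j)\le\rho_2L$. The number of strings that cover $(i,j)$ is thus at least
\[
\frac1{L+1}\binom{2L/3}{2\alpha L/3}\binom{L/3}{\beta L/3}\ge\frac{2^{(1-\eta)L}}{(L+1)^3}.
\]
By averaging, for any set of close pairs, some string covers a fraction at least $2^{-\eta L}/(L+1)^3$ of them. There are at most $4^L$ pairs, so the greedy algorithm ends after $O(L^42^{\eta L})$ steps. To implement it, keep for each string the number of uncovered pairs that it covers. Each pair is added to and removed from these $2^L$ counters once.
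\end{proof}

\subsection{Computing Part of a Matrix Product}

Fix a constant $\ell>0$. Let $L$ be the largest integer at most $\ell\log n$ that meets the divisibility conditions above, so that $2^L=\Theta(n^\ell)$. Define
\[
E(p,q,r)=\ell\eta+\omega(p-\ell\mu,\ q-\ell\nu,\ r).
\]

\begin{lemma}\label{lem:product}
Let $U$ be a matrix with $n^{p+o(1)}$ rows indexed by pairs $(u,i)$, and let $V$ be a matrix with $n^{q+o(1)}$ rows indexed by pairs $(u',j)$, where $i,j\in\{0,1\}^L$. Let both have the same $n^{r+o(1)}$ columns, and let $Q$ be a letter. Given the cover of Lemma~\ref{lem:cover}, the numbers
\begin{equation}\label{eq:coeff}
\sum_{i,j}W[i,j]\,(UV^{\mathsf T})[(u,i),(u',j)],
\end{equation}
for all $u,u'$ and all $W\in\cW_Q$, can be computed with exponent $E(p,q,r)$.
\end{lemma}
\begin{proof}
A word in $\cW_Q$ has at most $L/2$ letters other than $Q$. One of the three other letters, say $Q'$, accounts for at least a third of them. So at most $L/3$ letters of the word lie outside $\{Q,Q'\}$. We treat the three choices of $Q'$ separately, and for each one we compute~\eqref{eq:coeff} for all words with this property.

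\emph{Changing the basis.}
Up to sign, $Q^{-1}Q'$ is a letter other than $I$. Its eigenvalues are $\pm1$ or $\pm\sqrt{-1}$. Choose $T_2$ over $\mathbb Q(\sqrt{-1})$ such that $T_2^{-1}Q^{-1}Q'T_2$ is diagonal, and put $T_1=T_2^{-1}Q^{-1}$. Then $T_1QT_2$ and $T_1Q'T_2$ are diagonal. If $Q''$ is one of the two remaining letters, then $Q^{-1}Q''$ anticommutes with $Q^{-1}Q'$, so $T_1Q''T_2$ has a zero diagonal.

Obtain $\tilde U$ from $U$ by applying $((T_1^{-1})^{\mathsf T})^{\otimes L}$ to the index $i$. Obtain $\tilde V$ from $V$ by applying $(T_2^{-1})^{\otimes L}$ to the index $j$. By Yates's algorithm this has exponent $\max(p,q)+r$, which is at most $E(p,q,r)$ because $\mu,\nu\le\eta$. The value~\eqref{eq:coeff} does not change if we replace $U,V,W$ by $\tilde U,\tilde V$ and
\[
\tilde W=(T_1W_1T_2)\otimes\dots\otimes(T_1W_LT_2).
\]
Let the \emph{shift} $\sigma\in\{0,1\}^L$ of $W$ mark the positions whose letter is outside $\{Q,Q'\}$. Then $\tilde W[i,j]=0$ unless $j=i\oplus\sigma$. Our words have $|\sigma|\le L/3$, so we need only the entries of $\tilde U\tilde V^{\mathsf T}$ for which $(i,j)$ is close.

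\emph{Multiplying.}
For each string $v$ of the cover, take the rows $(u,i)$ of $\tilde U$ with $\dist(v,i)\le\rho_1L$ and the rows $(u',j)$ of $\tilde V$ with $\dist(v,j)\le\rho_2L$. Compute all their inner products. A ball of radius $\rho L\le L/2$ has at most $2^{h(\rho)L}$ elements. The two submatrices therefore have at most $n^{p-\ell\mu+o(1)}$ and $n^{q-\ell\nu+o(1)}$ rows. There are at most $n^{\ell\eta+o(1)}$ strings $v$, so this step has exponent $E(p,q,r)$. It produces every entry for which $(i,j)$ is close.

\emph{Extracting the values.}
Fix $u,u'$ and a shift $\sigma$ with $|\sigma|\le L/3$. There are $2^L$ entries with $j=i\oplus\sigma$, and $2^L$ words with shift $\sigma$. The linear map from these entries to the values~\eqref{eq:coeff} of these words is a Kronecker product of $L$ matrices of order $2$, one for each position. Yates's algorithm applies it with $O(L)$ operations per entry. In total, this is $O(L)$ times the number of entries already computed.
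\end{proof}

\subsection{Clique Sums on Four Groups}

\begin{lemma}\label{lem:four}
Consider a clique sum on indices $a,b,c,d$ with ranges of sizes $n^{s_a},n^{s_b},n^{s_b},n^{s_d}$. For every admissible pair and every $0<\ell\le\min(s_a,s_d/2)$, the sum can be evaluated with exponent
\[
\max\big\{\,E(s_a+s_b,\,s_d,\,s_b),\quad s_d-2\ell+E(s_a+\ell,\,s_b+\ell,\,\ell),\quad s_a+2s_b,\quad 3\ell\,\big\}.
\]
\end{lemma}
\begin{proof}
Pad the ranges of $a$ and $d$ to multiples of $2^L$ and $4^L$. Let
\[
P_{bc}(a)=w(a,b)w(a,c)w(b,c),\quad X(a,d)=w(a,d),\quad Y_b(d)=w(b,d),\quad Z_c(d)=w(c,d).
\]
Building $P$ has exponent $s_a+2s_b$, and building the cover has exponent $3\ell$. The arrays $\hat X,\hat Y_b,\hat Z_c$ are built in time linear in their size. Apply Lemma~\ref{lem:split} for each pair $b,c$ and add the results. The clique sum equals
\begin{equation}\label{eq:four}
\sum_{W\in\cW_J}\sum_{\tau,b}\gamma_W\,[XY_b]_{W,\tau}\Big(\sum_c[P_{bc}Z_c]_{W,\tau}\Big)
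+\sum_{W\in\cW_I}\sum_{\tau,c}\gamma'_W\,[XZ_c]_{W,\tau}\Big(\sum_b[P_{bc}Y_b]_{W,\tau}\Big).
\end{equation}
Consider the first sum. The numbers $\sum_c[P_{bc}Z_c]_{W,\tau}$ are the values~\eqref{eq:coeff} for the matrices
\[
U\big[((a_0,b),i),\,c\big]=P_{bc}(a_0i),\qquad V\big[((d_0,t,z_0),j),\,c\big]=\hat Z_c(d_0,t,z_0j).
\]
By Lemma~\ref{lem:product}, computing them has exponent $E(s_a+s_b,s_d,s_b)$.

For each fixed $d_0$, the numbers $[XY_b]_{W,\tau}$ are the values~\eqref{eq:coeff} for the matrices
\[
U\big[((a_0,t),i),\,x\big]=\hat X(a_0i,d_0,x,t),\qquad V\big[((b,z_0),j),\,x\big]=\hat Y_b(d_0,x,z_0j).
\]
Computing them has exponent $E(s_a+\ell,s_b+\ell,\ell)$, and there are $O(n^{s_d-2\ell})$ values of $d_0$.

The first sum in~\eqref{eq:four} is now a weighted inner product of two lists that we have computed. The second sum is evaluated in the same way, after exchanging $b$ with $c$, $Y$ with $Z$, $x$ with $y$, and $J$ with $I$. The cost is the same because $b$ and $c$ have ranges of equal size.
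\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
To six decimal places,
\[
h(\tfrac18)=0.543564,\quad h(\tfrac16)=0.650022,\quad h(\tfrac14)=0.811278,\quad h(\tfrac13)=0.918296 .
\]

For $k=4$, take $s_a=s_b=s_d=1$, $\ell=\frac12$ and $(\alpha,\beta)=(\frac18,\frac14)$. Then $\rho_1=\frac16$ and $\rho_2=\frac13$, so
\[
\ell\eta<0.18360,\qquad \ell\mu>0.17498,\qquad \ell\nu>0.04085 .
\]
The first two terms of Lemma~\ref{lem:four} satisfy
\begin{align*}
E(2,1,1)&\le0.18360+\Phi(1.82502,\,0.95915,\,1)<0.18360+2.93679<3.1204,\\
E(\tfrac32,\tfrac32,\tfrac12)&\le0.18360+\Phi(1.33,\,1.46,\,0.5)<3.06 .
\end{align*}
The other two terms are $3$ and $\frac32$.

For $k=5$, let $d$ be a pair of vertices. Take $s_a=s_b=1$, $s_d=2$, $\ell=1$ and $(\alpha,\beta)=(\frac18,\frac12)$. Then $\rho_1=\rho_2=\frac14$, so $\eta<0.30430$ and $\mu=\nu>0.18872$. The first two terms both equal
\[
E(2,2,1)\le0.30430+\Phi(1.81128,\,1.81128,\,1)<0.30430+3.63147<3.936 .
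\]
The other two terms equal $3$.
\end{proof}

\section{Deterministic Algorithms for Large Cliques}\label{sec:large}

\subsection{Clique Sums on Five Groups}

\begin{lemma}\label{lem:five}
Consider a clique sum on indices $a,b,c,d,e$ with ranges of sizes $n^{s_a},n^{s_b},n^{s_b},n^{s_d},n^{s_e}$. For every $0<\ell\le\min(s_a,s_d/2)$, the sum can be evaluated with exponent
\[
\max\big\{\,\omega(s_a+s_b+s_d-\theta\ell,\ s_e,\ s_b),\quad s_a+s_b+s_d+s_e+\ell,\quad s_a+2s_b+s_d\,\big\}.
\]
\end{lemma}
\begin{proof}
Let $L=\lfloor\ell\log n\rfloor$, and pad as before. Define $P_{bc},Y_b,Z_c$ as in Lemma~\ref{lem:four}, and let $X_e(a,d)=w(a,d)w(a,e)w(d,e)$. The clique sum is
\[
\sum_{b,c,e}w(b,e)\,w(c,e)\sum_{a,d}P_{bc}(a)X_e(a,d)Y_b(d)Z_c(d).
\]
Apply Lemma~\ref{lem:split} to the inner sum. Its first part contributes $\sum_{c,e}w(c,e)\,(M_1M_2)[e,c]$, where
\[
M_1\big[e,(b,\tau,W)\big]=\gamma_W\,w(b,e)\,[X_eY_b]_{W,\tau},\qquad
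M_2\big[(b,\tau,W),c\big]=[P_{bc}Z_c]_{W,\tau},
\]
and $W$ ranges over $\cW_J$. By~\eqref{eq:count}, the number of triples $(b,\tau,W)$ is at most
\[
n^{s_b}\cdot n^{s_a+s_d}2^{-2L+o(L)}\cdot2^{(2-\theta)L}=n^{s_a+s_b+s_d-\theta\ell+o(1)} .\]
So the product $M_1M_2$ has the first exponent in the statement.

To build $M_1$, fix $e,b,\tau$. Compute the $4^L$ sums over $x$ in the definition of $[X_eY_b]_{W,\tau}$ directly, with $O(m)$ operations each. The map from these sums to the values for all $4^L$ words is the $L$-th Kronecker power of a $4\times4$ matrix, and we apply it by Yates's algorithm. Over all $e,b,\tau$, this has the second exponent. We build $M_2$ in the same way, with no sum over $x$, which has the third exponent.

The second part of Lemma~\ref{lem:split} contributes $\sum_{b,e}w(b,e)\,(M_1'M_2')[e,b]$, where $W$ ranges over $\cW_I$ and
\[
M_1'\big[e,(c,\tau,W)\big]=\gamma'_W\,w(c,e)\,[X_eZ_c]_{W,\tau},\qquad
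M_2'\big[(c,\tau,W),b\big]=[P_{bc}Y_b]_{W,\tau}.
\]
It has the same cost.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Apply Lemma~\ref{lem:five} with a parameter $N$ in place of $n$, and with
\[
s_a=\ell=0.018,\qquad s_d=0.036,\qquad s_b=0.307,\qquad s_e=0.332 .
\]
These satisfy $s_a+2s_b+s_d+s_e=1$. The first term of the lemma is at most
\[
\Phi(0.357265,\,0.332,\,0.307)<0.74864,
\]
and the other two are $0.711$ and $0.668$. Such a clique sum is therefore evaluated with $O(N^{0.74864})$ operations.

For $k$-Clique, set $N=n^k$. Divide the $k$ indices into five groups of sizes at most $\lceil s_ak\rceil$, $\lceil s_bk\rceil$, $\lceil s_bk\rceil$, $\lceil s_dk\rceil$ and $\lceil s_ek\rceil$. The range of each group exceeds the allowed size by a factor of at most $n$. Cutting each range into $n$ pieces gives $n^5$ clique sums of the allowed size, and the bound follows.

For Max-Cut and Max-$2$-SAT we follow Williams~\cite{Wil05}. There are $n$ Boolean variables and $n^{O(1)}$ constraints, each on at most two variables. Set $N=2^n$, and divide the variables into five groups in the same proportions. Each index ranges over the assignments to one group. Assign every constraint to a pair of groups that contains its variables. For two partial assignments, let the weight be $2^{(n+1)g}$, where $g$ is the number of constraints assigned to that pair which they satisfy. Written in base $2^{n+1}$, the clique sum lists, for each $g$, how many assignments satisfy exactly $g$ constraints. All numbers have $n^{O(1)}$ bits, so the time is $2^{0.74864n}n^{O(1)}=O(2^{0.7487n})$.
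\end{proof}

\subsection{Other Clique Sizes}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
The case $k=5$ is part of Theorem~\ref{thm:small}. There are two other cases.

\emph{Case 1: $k=3s$ with $s\ge9$.}
Here $\beta_k=9s/4$. Apply Lemma~\ref{lem:five} with $s_a=s_d=1$, $s_b=s-1$, $s_e=s$ and $\ell=\frac12$. Its last two terms are at most $2s+\frac32<9s/4$. With $g=0.89625>1-\theta/2$, its first term is at most
\[
\Phi(s+g,\,s,\,s-1)=\frac{9s}4-\frac{3(1-g)}4+\frac14\Big(\frac1{s-1}+\frac g{s(s-1)}+\frac{g(1+g)}{s+g}\Big).
\]
The last summand decreases with $s$, and it is below $0.0774$ at $s=9$. Since $3(1-g)/4>0.0778$, the exponent is below $9s/4$.

\emph{Case 2: $k=2s+s'+1$ with $s\ge1$, $s'\in\{s,s+1\}$ and $k\ne5$.}
Here $\beta_k=\Phi(s+1,s',s)$. Since $1/s\ne1/(s+1)+1/s'$, equation~\eqref{eq:Phi} gives $\beta_k>s+s'+1$. Apply Lemma~\ref{lem:four} with $s_a=1$, $s_b=s$ and $s_d=s'$. By the bound $\omega(p,q,r)\le p+q+r$, its last three terms are at most $s+s'+1+2\ell$. This is below $\beta_k$ for small $\ell$.

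Let $\phi_1,\phi_2$ be the partial derivatives of $\Phi$ in its first two arguments at $(s+1,s',s)$. The first term of the lemma is at most
\[
\beta_k-\ell\,(\phi_1\mu+\phi_2\nu-\eta)+O(\ell^2).
\]
It therefore suffices to find an admissible pair with $\phi_1\mu+\phi_2\nu>\eta$.

If $s'=s$, then $\phi_1=1-\kappa^2/4$ and $\phi_2=(2+\kappa)/4$, where $\kappa=s/(s+1)<1$. This gives
\[
\frac{(1-\phi_1)(1-\phi_2)}{\phi_1\phi_2}=\Big(\frac\kappa{2+\kappa}\Big)^2<\frac19 .
\]
If $s'=s+1$, then $\phi_1=\phi_2=\frac34+\frac1{4s}$. In both cases, $1\ge\phi_1\ge\phi_2$ and
\begin{equation}\label{eq:cond}
9(1-\phi_1)(1-\phi_2)<\phi_1\phi_2 .
\end{equation}

For small rationals $\xi\ge\zeta\ge0$, let
\[
\alpha=\tfrac12-\tfrac38(\xi+\zeta),\qquad \beta=\tfrac12-\tfrac34(\xi-\zeta).
\]
This pair is admissible, with $\rho_1=(1-\xi)/2$ and $\rho_2=(1-\zeta)/2$. From $1-h(\frac{1-t}2)=t^2/(2\ln2)+O(t^4)$ we get
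\[
2\ln2\cdot(\phi_1\mu+\phi_2\nu-\eta)=\big(\phi_1-\tfrac98\big)\xi^2+\big(\phi_2-\tfrac98\big)\zeta^2+\tfrac34\xi\zeta+O(\xi^4).
\]
Inequality~\eqref{eq:cond} is equivalent to $(\frac98-\phi_1)(\frac98-\phi_2)<\frac9{64}$. So the quadratic form on the right is indefinite, and it is positive at some rational point. Replacing the coordinates of that point by their absolute values does not decrease the form. Neither does sorting them so that $\xi\ge\zeta$, because $\phi_1\ge\phi_2$. Scaling the point down makes the error term negligible and gives the required pair.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ABV15} A.~Abboud, A.~Backurs, and V.~Vassilevska Williams. If the current clique algorithms are optimal, so is Valiant's parser. In \emph{FOCS}, 2015.

\bibitem{AGI19} A.~Abboud, L.~Georgiadis, G.~F. Italiano, R.~Krauthgamer, N.~Parotsidis, O.~Trabelsi, P.~Uzna\'nski, and D.~Wolleb-Graf. Faster algorithms for all-pairs bounded min-cuts. In \emph{ICALP}, 2019. arXiv:1807.05803.

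\bibitem{AJ23} S.~Akmal and C.~Jin. An efficient algorithm for all-pairs bounded edge connectivity. In \emph{ICALP}, 2023. arXiv:2305.02132.

\bibitem{ALPPW26} J.~Alman, B.~Li, N.~Pant, K.~Pratt, and R.~Williams. Finding hypercliques faster than brute force. arXiv:2611.05082, 2026.

\bibitem{ABZ26} A.~Amanov, M.~van den Berg, and J.~Zuiddam. Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054, 2026.

\bibitem{AKK22} P.~Austrin, P.~Kaski, and K.~Kubjas. Tensor network complexity of multilinear maps. \emph{Theory of Computing}, 18, 2022.

\bibitem{Beh46} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc.\ Natl.\ Acad.\ Sci.\ USA}, 32, 1946.

\bibitem{BGL17} K.~Bringmann, A.~Gr{\o}nlund, and K.~G. Larsen. A dichotomy for regular expression membership testing. In \emph{FOCS}, 2017.

\bibitem{CLP17} E.~Croot, V.~F. Lev, and P.~P. Pach. Progression-free sets in $\mathbb Z_4^n$ are exponentially small. \emph{Annals of Mathematics}, 185, 2017.

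\bibitem{Dub10} M.~Dubiner. Bucketing coding and information theory for the statistical high-dimensional nearest-neighbor problem. \emph{IEEE Trans.\ Inform.\ Theory}, 56, 2010.

\bibitem{EG04} F.~Eisenbrand and F.~Grandoni. On the complexity of fixed parameter clique and dominating set. \emph{Theoretical Computer Science}, 326, 2004.

\bibitem{Fis26} N.~Fischer. The Hyperclique Hypothesis is false. arXiv:2611.03880, 2026.

\bibitem{HLSW23} Z.~Huang, Y.~Long, T.~Saranurak, and B.~Wang. Tight conditional lower bounds for vertex connectivity problems. In \emph{STOC}, 2023.

\bibitem{MO15} A.~May and I.~Ozerov. On computing nearest neighbors with applications to decoding of binary linear codes. In \emph{EUROCRYPT}, 2015.

\bibitem{NP85} J.~Ne\v{s}et\v{r}il and S.~Poljak. On the complexity of the subgraph problem. \emph{Comment.\ Math.\ Univ.\ Carolin.}, 26, 1985.

\bibitem{OAI26a} OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, October 2026.

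\bibitem{OAI26b} OpenAI. The matrix multiplication exponent is nine fourths. Preprint, November 2026. As cited in arXiv:2612.07975.

\bibitem{RS78} I.~Z. Ruzsa and E.~Szemer\'edi. Triple systems with no six points carrying three triangles. In \emph{Combinatorics (Keszthely, 1976)}, North-Holland, 1978.

\bibitem{Rect26} The exponents for rectangular matrix multiplication are also tight. Preprint, 2026. As cited in arXiv:2612.07975.

\bibitem{Uzn26} P.~Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.

\bibitem{Wil05} R.~Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. \emph{Theoretical Computer Science}, 348, 2005.

\end{thebibliography}
\end{document}
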